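\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath}
\usepackage{latexsym}

\title{Boxes are extremal for Pr\'ekopa-Leindler type inequalities with an intersection term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\proof}{\noindent{\it Proof: }}
\newcommand{\proofbox}{\mbox{ $\Box$}\\}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tr}{{\rm tr}\,}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\vr}{{\rm vr}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{coro}[lemma]{COROLLARY}
\newtheorem{prop}[lemma]{PROPOSITION}

\begin{document}

\maketitle

\begin{abstract}
We consider inequalities for any number of centered log-concave functions on $\R^n$ whose larger side consists of Pr\'ekopa-Leindler type terms and the integral of one pointwise product. Such an inequality is shown to hold in every dimension as soon as it holds for segments. This yields a comparison between arbitrary centered convex bodies and boxes. Dar's conjecture, the exact stability constant of the Brunn-Minkowski inequality for every weight, and the (B)-conjecture are special cases.
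\end{abstract}

\noindent MSC Subject Index: 26D15, 52A40

\section{Introduction}

The volume of a convex body $K\subset\R^n$ is denoted by $|K|$, and we set $\vr(K)=|K|^{1/n}$. A convex body, or a log-concave function with positive finite integral, is {\it centered} if its centroid is the origin $o$. Figalli, Maggi, Pratelli \cite{FMP09} strengthened the Brunn-Minkowski inequality to
\begin{equation}
\label{FMP}
\vr(K+L)\geq(\vr(K)+\vr(L))\left(1+\gamma^*(n)\,\sigma^{-1/n}A(K,L)^2\right).
\end{equation}
Here $\sigma\geq1$ is the ratio of the two volumes, and $A(K,L)$ is the least volume of the symmetric difference of homothetic copies of $K$ and $L$ of volume one. The constant was improved by Segal \cite{Seg12} and by Kolesnikov, Milman \cite{KoM}, whose bound is of order $n^{-5}$ now that the Kannan-Lov\'asz-Simonovits conjecture is settled (see \cite{BKL}). Harutyunyan \cite{Har18} conjectured that the right order is $n^{-2}$. By \cite{Seg12}, this would follow from the conjecture of Dar \cite{Dar99} that
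\begin{equation}
\label{Dar}
\vr(K+L)\geq M+\frac{\vr(K)\,\vr(L)}{M}\mbox{ \ for \ }M=\max_{x\in\R^n}\vr(K\cap(x+L)).
\end{equation}
Xi, Leng \cite{XiL16} verified \eqref{Dar} in the plane (see also Xi \cite{Xi26}).

The functional form of the Brunn-Minkowski inequality reads as follows.

\begin{theo}[Pr\'ekopa-Leindler]
If $\lambda\in(0,1)$, and integrable $f,g,h\geq0$ on $\R^n$ satisfy $h((1-\lambda)x+\lambda y)\geq f(x)^{1-\lambda}g(y)^\lambda$ for all $x,y$, then $\int h\geq(\int f)^{1-\lambda}(\int g)^\lambda$.
\end{theo}

For log-concave functions, B\"or\"oczky, De \cite{BoD21} showed that a relative deficit $\varepsilon$ forces the normalized $f$ and $g$ to be, up to translation, $c^nn^n(\varepsilon/\tau)^{1/19}$ close in $L_1$, where $\tau=\min\{\lambda,1-\lambda\}$. Figalli, van Hintum, Tiba \cite{FHT} obtained the optimal exponent $\frac12$, even for measurable functions, and Machado, Ramos \cite{MaR} obtained the bound $e^{cn}\sqrt{\varepsilon/\tau}$ when one of the functions is log-concave.

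Each of these statements bounds an overlap from below in terms of a Minkowski sum, and both conjectures above predict that boxes with parallel edges are the worst case. For boxes, a multiplicative inequality among volumes is just a product of inequalities for segments. We prove that testing on segments is always sufficient, for any number of functions and sums, provided that a single overlap is involved.

Let ${\cal T}=[0,\infty)^m\backslash\{o\}$. For $t=(t^1,\ldots,t^m)\in{\cal T}$ and an $m$-tuple $x$ of numbers, vectors, matrices or convex bodies, we write $t\cdot x=\sum_it^ix_i$.

\begin{theo}
\label{main}
Let $s,s',t_1,\ldots,t_l\in{\cal T}$, $l\geq0$, let $c_1,\ldots,c_m,d_1,\ldots,d_l,\Gamma>0$ and $d_0\geq0$, and assume that
\begin{equation}
\label{segments}
\prod_{i=1}^ma_i^{c_i}\leq\Gamma\,\min\{s\cdot a,s'\cdot a\}^{d_0}\prod_{j=1}^l(t_j\cdot a)^{d_j}
\mbox{ \ for all $a\in(0,\infty)^m$.}
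\end{equation}
If $f_1,\ldots,f_m,u,v,h_1,\ldots,h_l:\R^n\to[0,\infty)$ are log-concave, the $f_i$ are centered, and
\begin{equation}
\label{pointwise}
\prod_{i=1}^mf_i(x_i)^{c_i}\leq\big(u(s\cdot x)\,v(s'\cdot x)\big)^{d_0}\prod_{j=1}^lh_j(t_j\cdot x)^{d_j}
\mbox{ \ for all $x\in(\R^n)^m$,}
\end{equation}
then
$$
\prod_{i=1}^m\left(\int_{\R^n}f_i\right)^{c_i}\leq\Gamma^n\left(\int_{\R^n}uv\right)^{d_0}\prod_{j=1}^l\left(\int_{\R^n}h_j\right)^{d_j}.
$$
\end{theo}
\noindent{\bf Remark } Indicator functions of cubes show that \eqref{segments} is also necessary. If $d_0=0$, the theorem is a case of the forward-reverse Brascamp-Lieb inequality (see Courtade, Liu \cite{CoL21}). The new feature is that $u$ and $v$ are evaluated at different points in \eqref{pointwise}, but at the same point in the conclusion.\\

The geometric content of Theorem~\ref{main} is the following comparison. In it, $\vr$ of a box is understood in the dimension of that box.

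\begin{theo}
\label{boxes}
Let $K_1,\ldots,K_m\subset\R^n$ be centered convex bodies, let $s,s'\in{\cal T}$ and $\varepsilon>0$. There exist centered coordinate boxes $B_1,\ldots,B_m$ in some $\R^N$ such that $\vr(B_i)=\vr(K_i)$ for each $i$, and
\begin{eqnarray*}
\vr(t\cdot B)&\leq&(1+\varepsilon)\,\vr(t\cdot K)\mbox{ \ for every $t\in{\cal T}$,}\\
\vr\big((s\cdot B)\cap(s'\cdot B)\big)&\leq&(1+\varepsilon)\,\vr\big((s\cdot K)\cap(s'\cdot K)\big).
\end{eqnarray*}
\end{theo}

Let us turn to the consequences for stability. We put
$$
\Theta_\lambda(\rho)=(1-\lambda)\rho^{-\lambda}+\lambda\rho^{1-\lambda}.
$$

\begin{coro}
\label{two}
Let $0<\lambda\leq\frac12$, and let $f,g$ be centered log-concave probability densities on $\R^n$. If $h$ is integrable and $h((1-\lambda)x+\lambda y)\geq f(x)^{1-\lambda}g(y)^\lambda$ for all $x,y$, then
$$
\int_{\R^n}h\geq\Theta_\lambda(\rho)^n\mbox{ \ for \ }\rho=\left(\int_{\R^n}\sqrt{fg}\right)^{2/n}.
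$$
\end{coro}

\begin{coro}
\label{bodies}
Let $K,L$ be centered convex bodies in $\R^n$, $n\geq2$.
\begin{description}
\item{(i)} The inequality \eqref{Dar} holds, even with $\vr(K\cap L)$ in place of $M$.
\item{(ii)} If $|K|=|L|=1$ and $\lambda\in(0,1)$, then
$$
\vr((1-\lambda)K+\lambda L)\geq1+\frac{\lambda(1-\lambda)}{2n^2}\,|K\Delta L|^2.
$$
For even $n$, the constant is best possible for every $\lambda$.
\end{description}
\end{coro}
\noindent{\bf Remark } It follows from (ii) that \eqref{FMP} holds with $\gamma^*(n)=\frac1{8n^2}$. Letting $\lambda\to0$ gives the anisotropic isoperimetric inequality for convex bodies in the form $V(K,\ldots,K,L)\geq1+\frac1{2n^2}|K\Delta L|^2$.\\

The next estimate replaces the bound $c^nn^nm^5(\varepsilon/(m\tau))^{1/19}$ of \cite{BoD21} for $m$ functions with weights at least $\tau$.

\begin{coro}
\label{many}
Let $f_1,\ldots,f_m$ be centered log-concave probability densities on $\R^n$, and let $\lambda_1,\ldots,\lambda_m>0$ have sum one. If $h(\sum_j\lambda_jx_j)\geq\prod_jf_j(x_j)^{\lambda_j}$ for all $x_j$, and $\int h\leq1+\varepsilon$ with $\varepsilon\in(0,1]$, then
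$$
\int_{\R^n}|f_i-h|\leq7\sqrt{\frac{(n+1)\varepsilon}{\lambda_i}}\mbox{ \ for $i=1,\ldots,m$.}
$$
\end{coro}

Theorem~\ref{main} also contains the (B)-conjecture and the dimensional Brunn-Minkowski inequality for even log-concave measures (see Section~\ref{secone}). These are known consequences \cite{Sar16,LMNZ} of the logarithmic Brunn-Minkowski inequality, which was recently proved by OpenAI \cite{OAI} for $o$-symmetric bodies and by Liu, Sun, Xiong \cite{LSX} for centered ones. The inequality $|K||L|\leq|K\cap L||K+L|$ for centered bodies, which is (i) without its first summand, is due to Milman, Nakamura, Tsuji \cite{MNT}.

We do not use these results, but we borrow ideas from their proofs. The functional $\cH$ below appears in \cite{LSX}. Integrating by parts in moment coordinates until a sum of squares remains is the method of \cite{OAI}, although our identity is a different one. Slicing products and passing to a Gaussian limit goes back to K.M. Ball's approach to the Brascamp-Lieb inequality, and is used in \cite{MNT}. We do not determine the equality cases, and we do not know whether Theorem~\ref{boxes} holds for several intersections simultaneously.

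Section~\ref{secone} lists the instances of \eqref{segments} that we need, and Section~\ref{secidea} explains the plan of the proof of Theorem~\ref{main}.

\section{Some one dimensional inequalities}
\label{secone}

\begin{lemma}
\label{onetwo}
For $0<\lambda\leq\frac12$ and $0<\rho\leq1$, there exists $\delta\geq0$ such that all $a,b>0$ satisfy
$$
a^{1-\lambda+\delta}b^{\lambda+\delta}\leq\frac{\rho^{-\delta}}{\Theta_\lambda(\rho)}\,\min\{a,b\}^{2\delta}\,((1-\lambda)a+\lambda b).
$$
\end{lemma}
\proof The function $\chi(r)=\log\Theta_\lambda(e^r)$ satisfies $\chi(0)=\chi'(0)=0$ and $\chi''(r)=(2\cosh\frac{r-r_0}2)^{-2}$, where $r_0=\log\frac{1-\lambda}\lambda\geq0$. Thus $\chi$ is convex, and for $\delta=-\chi'(\log\rho)\geq0$ we have
$$
\chi(r)\geq\chi(-|r|)\geq\chi(\log\rho)+\delta(|r|+\log\rho).
$$
Taking $r=\log(b/a)$ gives the claim.
\proofbox

\begin{lemma}
\label{onemany}
Let $\lambda_1,\ldots,\lambda_m>0$ have sum one, and let $0<\delta\leq\lambda_i$. If $a_1,\ldots,a_m>0$ and $\bar a=\sum_j\lambda_ja_j$, then
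$$
a_i^\delta\prod_{j=1}^ma_j^{(1+\delta)\lambda_j}\leq e^{\delta^2/\lambda_i}\min\{a_i,\bar a\}^{2\delta}\,\bar a.
$$
\end{lemma}
\proof We normalize $\bar a=1$ and set $r=\log a_i$. For $|y|\leq1$, we have $yr-(e^r-1-r)\leq(1+y)\log(1+y)-y\leq y^2$. Choosing $y=\pm\delta/\lambda_i$ yields
$$
-\sum_j\lambda_j\log a_j=\sum_j\lambda_j(a_j-1-\log a_j)\geq\lambda_i(e^r-1-r)\geq\delta|r|-\delta^2/\lambda_i.
$$
As the left hand side is non-negative, the lemma follows.
\proofbox

Already the AM-GM inequality is a deep instance of \eqref{segments}. Let $\mu$ have an even log-concave density $\varphi$, let $K,L$ be $o$-symmetric convex bodies, and take $m=2$, $l=0$, $d_0=c_1+c_2=1$, $s'=(c_1,c_2)$ and $v=\varphi$.

For $c_1=\frac12$, $s=\frac12(e^r,e^{-r})$, $f_1=\varphi{\bf 1}_{e^{-r}K}$, $f_2=\varphi{\bf 1}_{e^rK}$ and $u={\bf 1}_K$, we may take $\Gamma=1$. We obtain $\mu(K)^2\geq\mu(e^{-r}K)\mu(e^rK)$, which is the (B)-conjecture.

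For $s=(1-\lambda,\lambda)$, $f_1=\varphi{\bf 1}_K$, $f_2=\varphi{\bf 1}_L$ and $u={\bf 1}_{(1-\lambda)K+\lambda L}$, we may take $\Gamma=(\frac{c_1}{1-\lambda})^{c_1}(\frac{c_2}\lambda)^{c_2}$. Optimizing in $c_1$ shows that $\mu^{1/n}$ is concave on $o$-symmetric convex bodies.

\section{Ideas to verify Theorem~\ref{main}}
\label{secidea}

We fix data satisfying \eqref{segments}. Scaling $a$ shows that
\begin{equation}
\label{homog}
c_1+\ldots+c_m=d_0+d_1+\ldots+d_l.
\end{equation}
For $\Lambda\geq1$, a function $W$ on a Euclidean space is called {\it $\Lambda$-regular} if it is $C^\infty$ and $\Lambda^{-1}I\leq D^2W\leq\Lambda I$. For such a $W$, let
$$
\cH(W)=\min_z\,\log\int e^{-W(x)+\langle z,x\rangle}\,dx.
$$
The minimizer is the unique $z$ for which the probability measure proportional to $e^{-W(x)+\langle z,x\rangle}dx$ is centered. We call this measure $\mu_W$.

A {\it $\Lambda$-system} on $\R^n$ consists of $C^\infty$ convex functions $F_i,U,V,H_j$ such that $F_i$, $U+V$ and $H_j$ are $\Lambda$-regular, and
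\begin{equation}
\label{system}
d_0\big(U(s\cdot x)+V(s'\cdot x)\big)+\sum_jd_jH_j(t_j\cdot x)\leq\sum_ic_iF_i(x_i)
\end{equation}
for all $x\in(\R^n)^m$. Its {\it excess} is
$$
\Delta=\sum_ic_i\cH(F_i)-d_0\cH(U+V)-\sum_jd_j\cH(H_j).
$$
Theorem~\ref{main} will follow by approximation from the next statement.

\begin{theo}
\label{regular}
Every $\Lambda$-system on $\R^n$ satisfies $\Delta\leq n\log\Gamma$.
\end{theo}

To prove it, we consider the supremum $\kappa$ of $\Delta/n$ over all dimensions. We take $k$ copies of a system, and restrict them to parallel affine subspaces of codimension $q$. These sections form a $\Lambda$-system again. The excess of the $k$ copies is bounded by the average excess of the sections plus the value of a $q$-dimensional problem, which is almost Gaussian for large $k$. If this value is at most about $q\log\Gamma$, and $q$ is proportional to $n$, then $\kappa>\log\Gamma$ is impossible.

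In the Gaussian problem, the pair $U,V$ acts like the linear map $(\xi,\eta)\mapsto A\xi+(I-A)\eta$, where
\begin{equation}
\label{Adef}
A=\int x\,\nabla U(x)^{\top}\,d\mu_{U+V}(x).
\end{equation}
For an eigenvalue of $A$ with real part in $[0,1]$, this map produces a weighted mean of two lengths. Such a mean is at least the minimum that appears in \eqref{segments}. We do not control the individual eigenvalues, but we are free to choose the directions that are cut, and so the following bound suffices.

\begin{prop}
\label{key}
If $U,V$ are $C^\infty$ convex functions on $\R^n$ and $U+V$ is $\Lambda$-regular, then the eigenvalues $z_1,\ldots,z_n\in\mathbb{C}$ of the matrix \eqref{Adef} satisfy
$$
\sum_{\nu=1}^n(2\,{\rm Re}\,z_\nu-1)^2\leq n.
$$
\end{prop}

After the preparations in Section~\ref{secproperties}, we prove Proposition~\ref{key} in Section~\ref{seckey}. The sections are estimated in Section~\ref{secsections}, and Theorem~\ref{regular} is proved in Section~\ref{secregular}. The last two sections deduce the statements of the introduction.

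\section{Some properties of regular potentials}
\label{secproperties}

Let $W$ be $\Lambda$-regular on $\R^n$. Adding an affine function $\ell$ to $W$ leaves $\mu_W$ unchanged and subtracts $\ell(o)$ from $\cH(W)$. Comparison with quadratic functions therefore gives
\begin{equation}
\label{Hsize}
\left|\cH(W)+W(o)-\mbox{$\frac n2$}\log2\pi\right|\leq\mbox{$\frac n2$}\log\Lambda.
\end{equation}
We write $\Ent(X)=-\int\varrho\log\varrho$ for a random vector $X$ with density $\varrho$. By Jensen's inequality, every centered $X$ satisfies
\begin{equation}
\label{Gibbs}
\cH(W)\geq\Ent(X)-\E\,W(X),
\end{equation}
with equality if $X$ has law $\mu_W$.

By Brascamp, Lieb \cite{BrL76}, $\mu_W$ satisfies the Poincar\'e inequality with constant $\Lambda$. Together with the Cram\'er-Rao bound, this shows that its covariance matrix $\Sigma$ satisfies $\Lambda^{-1}I\leq\Sigma\leq\Lambda I$.

We use Theorem~4.1 of Courtade, Fathi, Pananjady \cite{CFP19}. It says that for an isotropic law on $\R^n$ with Poincar\'e constant $C_P$, the normalized sum of $k$ independent copies is within $\sqrt{n(C_P-1)/k}$ of the standard Gaussian in the quadratic Wasserstein distance. Hence the normalized sum $S$ of $k$ independent vectors with law $\mu_W$ can be coupled to a centered Gaussian $G$ with covariance $\Sigma$ so that
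\begin{equation}
\label{CLT}
\E|S-G|^2\leq\Lambda^3n/k.
\end{equation}

The potential in the next lemma comes from the moment map of Cordero-Erausquin, Klartag \cite{CEK15}, and the identity \eqref{Stein} is due to Fathi \cite{Fat19}. We include a proof because two-sided bounds are needed. Repeated indices are summed.

\begin{lemma}
\label{moment}
Let $W$ be $\Lambda$-regular, and let $X$ be centered with density $e^{-W}$. There exists a $\Lambda$-regular $\psi$ with $|D^3\psi(x)|\leq C(1+|x|)$ for some $C>0$ such that $\tau=(D^2\psi)^{-1}$ satisfies
\begin{equation}
\label{Stein}
\E\,X_jw(X)=\E\,\tau_{aj}(X)\,\partial_aw(X)\mbox{ \ for $w\in C_c^\infty(\R^n)$.}
\end{equation}
\end{lemma}
\proof Let ${\cal C}$ be the set of $C^{1,1}$ functions $\varphi$ with $\varphi(o)=0$, $\nabla\varphi(o)=o$ and $\Lambda^{-1}I\leq D^2\varphi\leq\Lambda I$. It is convex, and compact for locally uniform convergence.

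For $\varphi\in{\cal C}$, consider the Brenier map from the normalized $e^{-\varphi}$ to $e^{-W}$. By Caffarelli's contraction theorem \cite{Caf00}, this map and its inverse are $\Lambda$-Lipschitz. So it has the form $\nabla\tilde\varphi(\cdot-y)$ for unique $\tilde\varphi\in{\cal C}$ and $y\in\R^n$. As $X$ is centered, we have $\int\nabla\tilde\varphi(z-y)e^{-\varphi(z)}dz=o$, and $y$ stays bounded on ${\cal C}$. Uniqueness of the Brenier map now shows that $\varphi\mapsto\tilde\varphi$ is continuous, and the Schauder-Tychonoff theorem provides a fixed point $\varphi$. Since also $\int\nabla\varphi\,e^{-\varphi}=o$, strict monotonicity of $\nabla\varphi$ forces $y=o$. After adding a constant to $\varphi$, the map $\nabla\varphi$ pushes $e^{-\varphi}$ forward to $e^{-W}$.

The Legendre transform $\psi$ of $\varphi$ solves
$$
\log\det D^2\psi=\langle x,\nabla\psi\rangle-\psi-W,
$$
where the right hand side has gradient $D^2\psi\,x-\nabla W=O(1+|x|)$. By Caffarelli's interior $C^{2,\alpha}$ estimate \cite{Caf90} and Schauder theory, $\psi$ is $C^\infty$.

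For $x_0\in\R^n$ and $R=1+|x_0|$, we apply these estimates on the unit ball to $y\mapsto R^2\psi(x_0+y/R)$ minus its tangent at $o$. The Hessian bounds are unchanged, and the right hand side is Lipschitz uniformly in $x_0$. This gives uniform $C^{2,\alpha}$ bounds on a smaller ball. The formula for the gradient then bounds the right hand side in $C^{1,\alpha}$, and uniform $C^{3,\alpha}$ bounds follow. Thus $|D^3\psi(x_0)|\leq CR$.

Finally, \eqref{Stein} is integration by parts in $\int\partial_j\varphi\cdot w(\nabla\varphi)\,e^{-\varphi}$.
\proofbox

\section{Proof of Proposition~\ref{key}}
\label{seckey}

A linear change of variables replaces $A$ by a similar matrix, and adding affine functions to $U$ and $V$ does not affect it. We may thus assume that $e^{-W}$, where $W=U+V$, is the density of a centered probability measure $\mu$ with covariance $I$. In this section $\E$ is integration against $\mu$, and constants may depend on $n$ and $W$.

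Let $S=D^2W$, and let $\psi,\tau$ be as in Lemma~\ref{moment}. For a vector field $\xi$, let $\delta\xi=\langle\nabla W,\xi\rangle-{\rm div}\,\xi$, so that $\delta$ is the adjoint of $\nabla$. On matrix fields, $\delta$ acts column by column. Then \eqref{Stein} says that $\delta\tau=x$, and it extends to all $w$ in the Sobolev space $H^1(\mu)$. Since $\partial_b\delta\xi=\delta\partial_b\xi+S_{ab}\xi_a$, smooth vector fields satisfy Bochner's formula
\begin{equation}
\label{Bochner}
\langle\zeta,\nabla\delta\xi\rangle=\delta(\zeta_b\,\partial_b\xi)+\partial_b\xi_a\,\partial_a\zeta_b+\langle S\xi,\zeta\rangle.
\end{equation}

\begin{lemma}
\label{field}
For every symmetric matrix $B$, there exists a smooth symmetric matrix field $Y$ in $L^2(\mu)$ such that
\begin{eqnarray}
\label{weak}
\E\,Y_{aj}\,\partial_a\zeta_j&=&\E\langle Bx,\zeta\rangle\mbox{ \ for all vector fields $\zeta\in H^1(\mu)$,}\\
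\label{energy}
\E\,\tr(SY\tau^{-1}Y)&\leq&\tr B^2.
\end{eqnarray}
\end{lemma}
\proof For a vector field $\eta$, we write
$$
M_{bj}=\partial_b\eta_j,\qquad Z=\mbox{$\frac12$}(M+M^\top),\qquad Y=\tau Z\tau.
$$

{\bf Step 1.} We find $\eta$ such that \eqref{weak} holds. Integrating \eqref{Bochner} with $\xi=\zeta=\eta\in C_c^\infty$ and using $\tr M^2=2|Z|^2-|M|^2$ gives
$$
\E|M|^2\leq2\,\E|Z|^2+C\,\E|\eta|^2.
$$
Applying \eqref{Stein} to $x_jw^2$ shows that $\E|x|^2w^2\leq C\|w\|_{H^1(\mu)}^2$, so $H^1(\mu)$ embeds compactly in $L^2(\mu)$. Therefore the Fredholm alternative applies to the symmetric form in $(\eta,\zeta)$ on the left of \eqref{weak}. Its kernel consists of the fields $y+\Omega x$ with $\Omega$ antisymmetric. These are orthogonal to $Bx$, because $\mu$ is isotropic. We obtain a solution $\eta\in H^1(\mu)$. The system is strongly elliptic with smooth coefficients, so $\eta$ is smooth and $\delta Y=Bx$.

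We record two consequences. Taking $\zeta=\eta$ in \eqref{weak} and using \eqref{Stein}, we have
\begin{equation}
\label{test1}
\E\,\tr(MY)=\E\langle Bx,\eta\rangle=\E\,\tr(B\tau M).
\end{equation}
Next, \eqref{Stein} gives $\E\,x\,\nabla\psi^\top=I$. So the choice $\zeta=B\nabla\psi$ yields
\begin{equation}
\label{test2}
\E\,\tr(B\tau Z)=\tr B^2.
\end{equation}

{\bf Step 2.} We apply \eqref{Bochner} with $\xi,\zeta$ the $j$th columns of $Y$ and $\tau(Z+M)$, and then with the $j$th columns of $\tau$ and $\tau M\tau Z$. We sum over $j$ and subtract. The terms containing $S$ are $\tr(YS\tau(Z+M))$ and $\tr(YS\tau M)$, and so
\begin{equation}
\label{identity}
\tr(B\tau(Z+M))-\tr(MY)=\delta J+{\cal R}+\tr(SY\tau^{-1}Y),
\end{equation}
where
\begin{eqnarray*}
J_a&=&\partial_bY_{aj}\,(\tau(Z+M))_{bj}-\partial_b\tau_{aj}\,(\tau M\tau Z)_{bj},\\
{\cal R}&=&\partial_bY_{aj}\,\partial_a(\tau(Z+M))_{bj}-\partial_b\tau_{aj}\,\partial_a(\tau M\tau Z)_{bj}.
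\end{eqnarray*}

We claim that ${\cal R}\geq0$. This expression is invariant under linear changes of coordinates, if $\eta$ is treated as a covector and $\tau$ as a tensor with two upper indices. So we may compute it at a point where $\tau=I$. There $T_{abc}=\partial_a\tau_{bc}=-\partial_a\partial_b\partial_c\psi$ is totally symmetric. The tensors
$$
G_{abj}=\partial_jZ_{ab},\quad P_{abj}=T_{abc}Z_{cj},\quad\Pi_{abj}=T_{abc}M_{cj},\quad N_{abj}=\partial_a\partial_b\eta_j
$$
are symmetric in $a,b$. For two such tensors, let $\langle P,Q\rangle=P_{abj}Q_{abj}$ and $[P,Q]=P_{abj}Q_{ajb}$. Both forms are symmetric. Any full contraction of $P$ and $Q$ equals $\langle P,Q\rangle$ if their third indices are paired, and equals $[P,Q]$ otherwise. From $N_{ajb}+N_{bja}=2G_{abj}$ we get $[N,Q]=\langle G,Q\rangle$.

Now let $Q=G+P$. We have
\begin{eqnarray*}
\partial_bY_{aj}&=&P_{abj}+G_{ajb}+P_{bja},\\
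\partial_a(\tau Z)_{bj}&=&P_{abj}+G_{bja},\\
\partial_a(\tau M)_{bj}&=&\Pi_{abj}+N_{abj}.
\end{eqnarray*}
Hence the two terms in ${\cal R}$ are
\begin{eqnarray*}
\partial_bY_{aj}\,\partial_a(\tau(Z+M))_{bj}&=&\langle P,Q\rangle+[Q,Q]+\langle P,\Pi+N\rangle+[Q,\Pi+N],\\
T_{abj}\,\partial_a(\tau M\tau Z)_{bj}&=&\langle P,\Pi+N\rangle+[Q,\Pi].
\end{eqnarray*}
Their difference is ${\cal R}=\langle Q,Q\rangle+[Q,Q]$. Moreover,
$$
3\langle Q,Q\rangle+6[Q,Q]=\sum_{a,b,j}(Q_{abj}+Q_{ajb}+Q_{bja})^2\geq0,
$$
and therefore ${\cal R}\geq\frac12\langle Q,Q\rangle$, proving the claim.

{\bf Step 3.} The change of coordinates in Step 2 has bounded distortion. Thus $G=Q-P$ and Lemma~\ref{moment} imply $|DZ|\leq C\sqrt{\cal R}+C(1+|x|)|M|$, and in turn
$$
|J|\leq C|M|\sqrt{\cal R}+C(1+|x|)|M|^2.
$$
For $R\geq1$, let $0\leq\chi\leq1$ be a smooth function that equals $1$ for $|x|\leq R$, vanishes for $|x|\geq2R$, and has $|\nabla\chi|\leq C/R$. Then
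$$
|\E\,\chi^2\delta J|=2\,|\E\,\chi\langle\nabla\chi,J\rangle|\leq\E\,\chi^2{\cal R}+C\,\E\big(|M|^2{\bf 1}_{|x|\geq R}\big).
$$
We multiply \eqref{identity} by $\chi^2$, integrate, and let $R\to\infty$. By \eqref{test1} and \eqref{test2}, the left hand side tends to $\tr B^2$, and \eqref{energy} follows.
\proofbox

\noindent{\bf Proof of Proposition~\ref{key}: }
As $\E\,x\nabla W^\top=I$, we have $\E\,x\nabla(U-V)^\top=2A-I$. Let $B$ be the symmetric part of $2A-I$, and let $Y$ be given by Lemma~\ref{field}. We use \eqref{weak} with $\zeta=\nabla(U-V)$. Since $\pm2Y\leq\tau+Y\tau^{-1}Y$ and $D^2U,D^2V\geq0$, we obtain
$$
2\,\tr B^2=2\,\E\,\tr\big(Y(D^2U-D^2V)\big)\leq\E\,\tr(\tau S)+\E\,\tr(SY\tau^{-1}Y).
$$
Here $\E\,\tr(\tau S)=\E\langle x,\nabla W\rangle=n$, so \eqref{energy} yields $\tr B^2\leq n$. In a unitary basis where $A$ is triangular, the diagonal entries of the Hermitian matrix $B$ are $2\,{\rm Re}\,z_\nu-1$. The sum of their squares is at most $\tr B^2$.
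\proofbox

\section{The sections of the powers}
\label{secsections}

In this section and the next, $C$ denotes constants depending only on $\Lambda$ and the data in \eqref{segments}. It is essential that they depend neither on $n$ nor on $k$.

Let $k\geq2$, let $E\subset\R^n$ be a subspace of dimension $q\geq1$, and let $\pi:\R^n\to E$ be the orthogonal projection. For a covariance matrix $\Sigma$ on $\R^n$, we write $\Sigma^E=\pi\Sigma|_E$. The map $\iota x=(x,\ldots,x)/\sqrt k$ embeds $\R^n$ isometrically in $\R^{kn}$, and $E_k=(\iota E)^\bot$ has dimension $kn-q$. For a function $W$ on $\R^n$ and $\xi\in\R^n$, we set
$$
W^\oplus(x_1,\ldots,x_k)=\sum_iW(x_i),\qquad W_\xi(w)=W^\oplus(w+\iota\xi)\mbox{ \ for $w\in E_k$.}
$$
If $W$ is $\Lambda$-regular, then so is $W_\xi$. If $\xi$ is a centered Gaussian vector, then adding an affine function to $W$ does not change $\E\,\cH(W_\xi)-k\cH(W)$.

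\begin{lemma}
\label{lower}
Let $W$ be $\Lambda$-regular, and let $\Sigma$ be the covariance of $\mu_W$. If $p$ is a centered Gaussian in $E$ with covariance $\Sigma^E$, and $\xi=\Sigma(\Sigma^E)^{-1}p$, then
$$
\E\,\cH(W_\xi)\geq k\cH(W)-\Ent(p)-Cnk^{-1/4}.
$$
\end{lemma}
\proof We may assume that $e^{-W}$ is a centered probability density, so $\cH(W)=0$. Let ${\bf X}$ have density $e^{-W^\oplus}$, let $S=\iota^*{\bf X}$, and let $\varrho$ be the density of $y=\pi S$. We put
$$
b(y)=\E[S\,|\,y],\qquad\alpha(y)=\E[\iota^*\nabla W^\oplus({\bf X})\,|\,y],
$$
and note that $\E|\alpha(y)|^2\leq\int|\nabla W|^2e^{-W}=\int\tr(D^2W)\,e^{-W}\leq\Lambda n$.

The symmetry among the $k$ blocks gives $\E[{\bf X}\,|\,y]=\iota b(y)$. Given $y$, the vector ${\bf X}-\iota b(y)\in E_k$ is thus centered, with density $e^{-W_{b(y)}}/\varrho(y)$. Using this vector in \eqref{Gibbs}, Taylor's formula shows that
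$$
\cH(W_z)\geq\log\varrho(y)-\langle\alpha(y),z-b(y)\rangle-\mbox{$\frac\Lambda2$}|z-b(y)|^2\mbox{ \ for all $z\in\R^n$.}
$$
Gaussians maximize entropy for a given covariance, so $\E\log\varrho(y)\geq-\Ent(p)$. It remains to couple $\xi$ and $y$ so that $\E|\xi-b(y)|^2\leq Cn/\sqrt k$.

Let $G$ be as in \eqref{CLT}, let $p=\pi G$, and let $R=\Sigma(\Sigma^E)^{-1}$. Then $\|R\|\leq C$ and $\xi=Rp=\E[G\,|\,p]$. The derivative of $b$ in the direction $e\in E$ is
$$
e-{\rm Cov}\big(S,\langle\iota e,\nabla W^\oplus({\bf X})\rangle\,\big|\,y\big).
$$
By the Poincar\'e inequality for the conditional law, $b$ is $C$-Lipschitz. Hence so is $\phi(y)=b(y)-Ry$. Since $\E\,\phi(y)=o$, it follows that $\E|\phi(y)|^2\leq Cn$. Now
$$
\E|\phi(y)|^2=\E\langle S-Ry,\phi(y)\rangle-\E\langle G-Rp,\phi(p)\rangle,
$$
because the last term vanishes. By \eqref{CLT} and the Cauchy-Schwarz inequality, this difference is at most $Cn/\sqrt k$. As $\xi-b(y)=R(p-y)-\phi(y)$, the proof is complete.
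\proofbox

\begin{lemma}
\label{upper}
Let $U,V,A$ be as in Proposition~\ref{key}, let $\Sigma$ be the covariance of $\mu_{U+V}$, and assume that $\pi A=A'\pi$ for a linear map $A':E\to E$. Let $(\xi,\eta,r)$ be a centered Gaussian vector in $\R^n\times\R^n\times E$, where $r$ has covariance $\Sigma^E$, and $\xi,\eta$ have covariances at most $CI$. Then
\begin{eqnarray*}
\E\,\cH(U_\xi+V_\eta)&\leq&k\cH(U+V)-\Ent(r)+q\\
&&-\,\E\big\langle(\Sigma^E)^{-1}r,\,A'\pi\xi+(I-A')\pi\eta\big\rangle+Cnk^{-1/2}.
\end{eqnarray*}
\end{lemma}
\proof Adding affine functions to $U$ and $V$, we may assume that $e^{-U-V}$ is a centered probability density, under which $\nabla U$ and $\nabla V$ have mean $o$. Define ${\bf X},y,\varrho$ as in the previous proof for $W=U+V$, and let
$$
\alpha=\E[\iota^*\nabla U^\oplus({\bf X})\,|\,y],\qquad\beta=\E[\iota^*\nabla V^\oplus({\bf X})\,|\,y].
$$
The Poincar\'e inequality gives $\E|\alpha|^2+\E|\beta|^2\leq Cn$. Independence of the blocks gives $\E\,y\alpha^\top=\pi A$ and $\E\,y\beta^\top=\pi(I-A)$. In particular, $\E\langle\alpha+\beta,y\rangle=q$.

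The function $(\xi,\eta)\mapsto\log\int_{E_k}e^{-U_\xi-V_\eta}$ is concave by Pr\'ekopa's theorem. At the point $(y,y)$ it has value $\log\varrho(y)$ and gradient $-(\alpha,\beta)$. Therefore
\begin{equation}
\label{tangent}
\cH(U_\xi+V_\eta)\leq\log\varrho(y)-\langle\alpha,\xi-y\rangle-\langle\beta,\eta-y\rangle.
\end{equation}
By \eqref{CLT}, we can couple $y$ with $r$ so that $\E|y-r|^2\leq Cn/k$, and so that $y$ is conditionally independent of $(\xi,\eta)$ given $r$.

We have $\E[\xi\,|\,r]=Rr$ for $R=(\E\,\xi r^\top)(\Sigma^E)^{-1}$, and $\|R\|\leq C$. Hence $\E\langle\alpha,\xi\rangle=\E\langle\alpha,Rr\rangle$ differs by at most $Cnk^{-1/2}$ from
$$
\E\langle\alpha,Ry\rangle=\tr(R\pi A)=\tr(A'\pi R)=\E\langle(\Sigma^E)^{-1}r,A'\pi\xi\rangle.
$$
The same holds for $\beta$, $\eta$ and $I-A'$.

Finally, $-\log\varrho$ has gradient $\pi(\alpha+\beta)$. Its Hessian is the conditional mean of a compression of $D^2W^\oplus$ minus a covariance matrix, so it is at most $\Lambda I$. It follows that
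$$
\Ent(r)\leq-\E\log\varrho(r)\leq-\E\log\varrho(y)+Cnk^{-1/2}.
$$
Taking expectations in \eqref{tangent} now proves the lemma.
\proofbox

\section{Proof of Theorem~\ref{regular}}
\label{secregular}

Fix $\Lambda$, and let $\kappa$ be the supremum of $\Delta/n$ over all $n\geq1$ and all $\Lambda$-systems on $\R^n$. It is finite by \eqref{Hsize}, \eqref{homog} and the case $x=o$ of \eqref{system}. We suppose that $\gamma=\frac12(\kappa-\log\Gamma)>0$. Let $\theta>0$ be a small number, to be chosen in terms of $\gamma$, $\Lambda$ and the data only.

Consider any $\Lambda$-system on $\R^n$, with excess $\Delta$ and matrix $A$ as in \eqref{Adef}. Let $E\subset\R^n$ be the $A^\top$-invariant subspace belonging to the eigenvalues with real part in $[-\theta,1+\theta]$. Proposition~\ref{key} gives
\begin{equation}
\label{proportion}
q=\dim E\geq\omega n\mbox{ \ for \ }\omega=1-(1+2\theta)^{-2}.
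\end{equation}
Moreover, $\pi A=A'\pi$, where $A'$ is the adjoint of $A^\top|_E$. We fix a unitary basis of the complexification of $E$ in which $A'$ is upper triangular. Let $x_1,\ldots,x_q\in[-\theta,1+\theta]$ be the real parts of its diagonal entries.

Next we couple the Gaussians by triangular maps, in the manner of Knothe. Let $W$ be any of $F_i$, $U+V$, $H_j$, and let $\Sigma_W$ be the covariance of $\mu_W$. We write $\Sigma_W^E=T_WT_W^*$, where $T_W$ is upper triangular in the chosen basis with positive diagonal. The diagonal entries lie in $[\Lambda^{-1/2},\Lambda^{1/2}]$. For independent standard Gaussians $g_1,g_2$ in $E$, we put
$$
p_W={\rm Re}\,\big(T_W(g_1+\sqrt{-1}\,g_2)\big)\in E,
$$
where ${\rm Re}$ refers to the real structure of $E$. Then $\E\,p_Wp_{W'}^\top={\rm Re}(T_WT_{W'}^*)$. In particular, $p_W$ has covariance $\Sigma_W^E$, and
$$
\Ent(p_W)=e_q+\sum_{\nu=1}^q\log(T_W)_{\nu\nu}\mbox{ \ for \ }e_q=\mbox{$\frac q2$}\log(2\pi e).
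$$
Let $T=(T_{F_1},\ldots,T_{F_m})$, and let $a_\nu\in(0,\infty)^m$ be the $m$-tuple of the $\nu$th diagonal entries of these matrices. We define $\xi=(\xi_1,\ldots,\xi_m)$ by $\xi_i=\Sigma_{F_i}(\Sigma_{F_i}^E)^{-1}p_{F_i}$. Then $\pi\xi_i=p_{F_i}$, and $\xi_i$ has covariance at most $\Lambda I$.

For every value of $\xi$, the functions $(F_i)_{\xi_i}$, $U_{s\cdot\xi}$, $V_{s'\cdot\xi}$ and $(H_j)_{t_j\cdot\xi}$ form a $\Lambda$-system on $E_k$. Its excess $\Delta_\xi$ therefore satisfies
\begin{equation}
\label{sections}
\Delta_\xi\leq\kappa(kn-q).
\end{equation}
We now bound $\E\Delta_\xi$ from below. According to Lemma~\ref{lower},
\begin{equation}
\label{estF}
\E\,\cH((F_i)_{\xi_i})\geq k\cH(F_i)-e_q-\sum_\nu\log(a_\nu)_i-Cnk^{-1/4}.
\end{equation}

For $U+V$, we use Lemma~\ref{upper} with $r=p_{U+V}$. Let $w_\nu=(T_{U+V})_{\nu\nu}$ and $b_\nu=x_\nu\,s\cdot a_\nu+(1-x_\nu)\,s'\cdot a_\nu$. All matrices involved are upper triangular, so the expected scalar product in that lemma equals
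$$
{\rm Re}\;\tr\Big(T_{U+V}^{-1}\big(A'\,(s\cdot T)+(I-A')\,(s'\cdot T)\big)\Big)=\sum_\nu\frac{b_\nu}{w_\nu}.
$$
The ratio of $s\cdot a_\nu$ and $s'\cdot a_\nu$ lies in $[C^{-1},C]$. Hence
$$
b_\nu\geq(1-C\theta)\min\{s\cdot a_\nu,s'\cdot a_\nu\}.
$$
We choose $\theta$ so that $C\theta<1$ and $-d_0\log(1-C\theta)\leq\gamma$ for this $C$. Since $1-\log w-b/w\leq-\log b$ for $b,w>0$, we arrive at
\begin{equation}
\label{estUV}
\E\,\cH(U_{s\cdot\xi}+V_{s'\cdot\xi})\leq k\cH(U+V)-e_q-\sum_\nu\log b_\nu+Cnk^{-1/2}.
\end{equation}
The same argument applies to the pair $(H_j,0)$, for which the matrix \eqref{Adef} is $I$. It gives
\begin{equation}
\label{estH}
\E\,\cH((H_j)_{t_j\cdot\xi})\leq k\cH(H_j)-e_q-\sum_\nu\log(t_j\cdot a_\nu)+Cnk^{-1/2}.
\end{equation}

We combine \eqref{estF}, \eqref{estUV} and \eqref{estH}. The terms $e_q$ cancel by \eqref{homog}, and \eqref{segments} applied to each $a_\nu$ yields
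$$
\E\Delta_\xi\geq k\Delta-q(\log\Gamma+\gamma)-Cnk^{-1/4}.
$$
Together with \eqref{sections} and \eqref{proportion}, this implies
$$
\frac\Delta n\leq\kappa-\frac{\gamma\omega-Ck^{-1/4}}k.
$$
Fix $k$ with $Ck^{-1/4}<\gamma\omega$. Then the right hand side is less than $\kappa$, and depends neither on $n$ nor on the system. This contradicts the definition of $\kappa$.
\proofbox

\section{Proof of Theorem~\ref{main} and Theorem~\ref{boxes}}

\noindent{\bf Proof of Theorem~\ref{main}: }
If $d_0=0$, we put $u=v=e^{-|x|^2}$. Each $f_i$ is positive near $o$, hence so are $u$, $v$ and $h_j$ by \eqref{pointwise}. We may assume that the integrals on the larger side are finite. We may also assume that $u,v,h_j$ are upper semicontinuous, as this only increases them on null sets. Then $F_i=-\log f_i$, $U=-\log u$, $V=-\log v$ and $H_j=-\log h_j$ satisfy \eqref{system}, and $U+V$ and $H_j$ tend to infinity at infinity.

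Any $W$ among $U,V,H_j$ is the supremum of a sequence of affine functions $\ell_\nu$. The convex function
$$
W^{(r)}=\frac1r\log\left(\frac1r\sum_{\nu=1}^re^{r\ell_\nu}\right)
$$
is smooth, has bounded gradient and Hessian, and lies between $\max_{\nu\leq r}\ell_\nu-\frac{\log r}r$ and $W$. Replacing $U,V,H_j$ by these functions preserves \eqref{system}. The integrals of $uv$ and $h_j$ are recovered as $r\to\infty$, by dominated convergence. So we may assume that $U,V,H_j$ are smooth with bounded gradients and Hessians.

The left hand side of \eqref{system} is now Lipschitz. Therefore \eqref{system} holds up to an error $O(\varepsilon)$ when $F_i$ is replaced by
$$
F_i^\varepsilon(x)=\inf_y\left(F_i(y)+|x-y|^2/\varepsilon\right)\leq F_i(x).
$$
This function is convex with Hessian at most $\frac2\varepsilon I$. We convolve it with a smooth even probability density supported in the ball of radius $\varepsilon$, which increases it by an amount between $0$ and $\varepsilon$.

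Finally, we add $\varepsilon|x|^2$ to $U,V,H_j$, and add $C'\varepsilon(1+|x|^2)$ to each smoothed $F_i^\varepsilon$. For a suitable $C'$ independent of $\varepsilon$, we obtain a $\Lambda$-system $\tilde F_i,\tilde U,\tilde V,\tilde H_j$ for some $\Lambda$. Clearly $\cH(\tilde U+\tilde V)\leq\log\int uv$ and $\cH(\tilde H_j)\leq\log\int h_j$. As $f_i$ is centered, \eqref{Gibbs} gives $\cH(\tilde F_i)\geq\log\int f_i-O(\varepsilon)$. We apply Theorem~\ref{regular} and let $\varepsilon\to0$.
\proofbox

\noindent{\bf Proof of Theorem~\ref{boxes}: }
Let $\varepsilon'>0$. Since each $K_i$ contains $o$ in its interior, there exist $t_1,\ldots,t_l\in{\cal T}$ such that every $t\in{\cal T}$ with $\sum_it^i=1$ satisfies $t\leq t_j$ coordinatewise and $t_j\cdot K\subset e^{\varepsilon'}t\cdot K$ for some $j$. It is thus enough to treat these $t_j$. In $\R^m\times\R\times\R^l$, consider the points
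\begin{eqnarray*}
P(a)&=&\Big((\log a_i)_i,\ \log\min\{s\cdot a,s'\cdot a\},\ (\log t_j\cdot a)_j\Big)\mbox{ \ for $a\in(0,\infty)^m$,}\\
P_K&=&\Big((\log\vr(K_i))_i,\ \log\vr((s\cdot K)\cap(s'\cdot K)),\ (\log\vr(t_j\cdot K))_j\Big),
\end{eqnarray*}
and the cone ${\cal Q}=(-\infty,0]^m\times[0,\infty)^{1+l}$.

We claim that $P_K$ lies in the closure of ${\rm conv}\{P(a)\}+{\cal Q}$. Otherwise, a separating hyperplane provides an inequality \eqref{segments} with non-negative exponents that fails for the values of $\vr$ in $P_K$. We delete the factors with $d_j=0$, $j\geq1$, and multiply both sides by $\prod_ia_i$ to make all $c_i$ positive. This contradicts Theorem~\ref{main} for indicator functions.

So there exist $a_1,\ldots,a_N\in(0,\infty)^m$ such that $P_K$ is within $\varepsilon'$ of $\frac1N\sum_\nu P(a_\nu)+{\cal Q}$. Let $B_i\subset\R^N$ be the centered box with edge lengths $(a_1)_i,\ldots,(a_N)_i$. Then $\frac1N\sum_\nu P(a_\nu)$ is the point $P_B$ associated to these boxes. Dilating each $B_i$ by a factor at most $e^{\varepsilon'}$, we achieve $\vr(B_i)=\vr(K_i)$. The required inequalities hold with the factor $e^{3\varepsilon'}$.
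\proofbox

\section{Proof of Corollaries~\ref{two}, \ref{bodies} and \ref{many}}

In Corollaries~\ref{two} and \ref{many}, the smallest admissible $h$ is log-concave. We may therefore assume that $h$ is log-concave when applying Theorem~\ref{main}.\\

\noindent{\bf Proof of Corollary~\ref{two}: }
We have $0<\rho\leq1$. With $\delta$ from Lemma~\ref{onetwo},
$$
f(x)^{1-\lambda+\delta}g(y)^{\lambda+\delta}\leq\left(\sqrt{f(x)}\sqrt{g(y)}\right)^{2\delta}h((1-\lambda)x+\lambda y).
$$
Theorem~\ref{main} yields $1\leq\rho^{-n\delta}\Theta_\lambda(\rho)^{-n}\cdot\rho^{n\delta}\int h$.
\proofbox

\noindent{\bf Proof of Corollary~\ref{bodies}: }
We apply Corollary~\ref{two} to $f={\bf 1}_K/|K|$ and $g={\bf 1}_L/|L|$, for which
$$
\rho=\frac{\vr(K\cap L)^2}{\vr(K)\,\vr(L)}.
$$
The case $\lambda=\frac12$ is \eqref{Dar} with $\vr(K\cap L)$ in place of $M$. The right hand side of \eqref{Dar} is decreasing in $M$ as long as $M^2\leq\vr(K)\,\vr(L)$, and (i) follows.

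For (ii), we may assume $\lambda\leq\frac12$. Since $\Theta_\lambda'(\rho)=-\lambda(1-\lambda)\rho^{-1-\lambda}(1-\rho)$, we have
$$
\Theta_\lambda(\rho)\geq1+\mbox{$\frac12$}\lambda(1-\lambda)(1-\rho)^2.
$$
On the other hand, $|K\Delta L|=2(1-\rho^{n/2})\leq n(1-\rho)$, which proves the inequality.

For even $n$, let $K$ be the centered unit cube, and let $L$ be the centered box with $n/2$ edges of length $e^r$ and $n/2$ edges of length $e^{-r}$. As $r\to0^+$, we have $|K\Delta L|\sim nr$ and $\vr((1-\lambda)K+\lambda L)-1\sim\frac12\lambda(1-\lambda)r^2$. So the constant cannot be increased.
\proofbox

\noindent{\bf Proof of Corollary~\ref{many}: }
Let $\omega=\sqrt{(n+1)\varepsilon/\lambda_i}$. We may assume that $\omega\leq1$, and then $\delta=\sqrt{\varepsilon\lambda_i/(n+1)}\leq\lambda_i$.

For a log-concave $f$ on $\R^n$, let $\hat f(x,r)=e^{-r}$ if $e^{-r}\leq f(x)$, and let $\hat f(x,r)=0$ otherwise. This is a log-concave function on $\R^{n+1}$ with the same integral as $f$. Let $(o,\sigma_j)$ be the centroid of $\hat f_j$, let $\bar\sigma=\sum_j\lambda_j\sigma_j$, and put
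$$
g_j(x,r)=\hat f_j(x,r+\sigma_j),\qquad g(x,r)=\hat h(x,r+\bar\sigma).
$$
The $g_j$ are centered. For $z_1,\ldots,z_m\in\R^{n+1}$ and $\bar z=\sum_j\lambda_jz_j$, we have
$$
g_i(z_i)^\delta\prod_jg_j(z_j)^{(1+\delta)\lambda_j}\leq\left(\sqrt{g_i(z_i)}\sqrt{g(\bar z)}\right)^{2\delta}g(\bar z).
$$
By Lemma~\ref{onemany} and Theorem~\ref{main}, the number $\rho=\int\sqrt{g_ig}$ satisfies
$$
-2\delta\log\rho\leq\varepsilon+(n+1)\delta^2/\lambda_i=2\varepsilon,
$$
that is, $\rho\geq e^{-\omega}$.

Integrating in $r$ shows that $\rho=\int\min\{e^\sigma f_i,e^{-\sigma}h\}$ for $\sigma=\frac12(\sigma_i-\bar\sigma)$. In particular, $\rho\leq(1+\varepsilon)e^{-|\sigma|}$, and so
$$
\int\min\{f_i,h\}\geq e^{-|\sigma|}\rho\geq\frac{\rho^2}{1+\varepsilon}\geq1-2\omega-\varepsilon.
$$
This bound remains valid if $h$ is increased. We conclude that
$$
\int|f_i-h|=1+\int h-2\int\min\{f_i,h\}\leq4\omega+3\varepsilon\leq7\omega.\mbox{ \ $\Box$}
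$$

\end{document}
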